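\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{known}{Angenent's theorem}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\cB{\mathcal B}
\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}
\newcommand\cS{\mathcal S}
\newcommand\cU{\mathcal U}
\newcommand\cV{\mathcal V}
\newcommand\cZ{\mathcal Z}
\newcommand\gr{g_\circ}
\newcommand\PT{\mathbb PTS^2}
\newcommand\eps{\varepsilon}

\title{Satellite geodesics on two-spheres\\ without a twist condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A simple closed geodesic on a Riemannian two-sphere whose inverse rotation number $\rho$ differs from $1$ has, by a theorem of Angenent, closed geodesics as $(p,q)$ satellites for all $p/q$ between $1$ and $\rho$. We prove that such an interval of satellites exists for every smooth metric which is not Zoll, whatever its rotation numbers. We also prove that one $(p_0,q_0)$ satellite forces two $(p,q)$ satellites for every $p/q$ between $1$ and $p_0/q_0$.
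\end{abstract}

\section{Introduction}

Geodesics on a surface cross themselves and each other transversally. Under curve shortening, where a curve moves with normal velocity equal to its geodesic curvature $\kappa$, crossings can disappear but are never created. Angenent \cite{A} used these two facts to find closed geodesics with a prescribed pattern of crossings.

\medskip\noindent\emph{Flat knots.}
Let $\gamma$ be a simple closed curve on $S^2$. An immersed closed curve is a \emph{flat knot relative to $\gamma$} if it is tangent neither to itself nor to $\gamma$. Its \emph{type} is its connected component in the space of such curves.

\medskip
On the sphere, the existence theorem of \cite{A} concerns the types called $(p,q)$ satellites of a simple closed geodesic $\gamma$. It assumes a twist condition on the Jacobi fields along $\gamma$. Some hypothesis is needed, because a \emph{Zoll metric}, one whose geodesics are all simple, closed and of the same length, has no satellites with $p\ne q$. We show that Zoll metrics are the only exception.

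Our strategy is to run curve shortening for several metrics in succession, in the manner of a continuation map in Floer theory. At one end of the succession is the given metric, and at the other is an ellipsoid of revolution. A degree argument yields a solution which keeps its flat knot type for all time and is asymptotic to a satellite on the ellipsoid. At the opposite end it approaches either the geodesic we want or the $q$-fold cover of $\gamma$. The intermediate metrics are at our disposal, and we choose them to exclude the second outcome. There are three difficulties.

First, to make use of a satellite that is already known we must carry it to a satellite of the ellipsoid. Its diagram may change on the way by passing through triple points. We do this by many small changes of the metric.

Second, if no satellite is known we can only compare lengths. We let $p/q\to1$ and show that the long solutions then behave, on average, like solutions consisting of simple closed curves. The estimate comes from counting tangencies and applying the area formula.

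Finally, the set of shortest simple closed geodesics may be a complicated compact set. We use the Funk transform to construct an intermediate metric that moves such a set into a standard position.

\subsection{Satellites and the rotation number}
Identify $\gamma$ with the equator $\{z=0\}$ of the unit sphere and let $\phi$ be the longitude. For coprime positive integers $p,q$, a \emph{$(p,q)$ satellite} of $\gamma$ is a flat knot relative to $\gamma$ which, suitably oriented, has the type of the graph
\begin{equation}\label{eq:model}
z=\eps\sin(p\phi/q),\qquad \phi\in\R/2\pi q\Z .
\end{equation}
It meets $\gamma$ in $2p$ points and has $p(q-1)$ self-intersections. All fractions will be in lowest terms.

If $\gamma$ is a geodesic, its \emph{inverse rotation number} $\rho\ge0$ is half the mean number of zeros per period of a nonzero solution of $y''+Ky=0$, where $K$ is the Gauss curvature along $\gamma$. It is positive exactly when $\gamma$ has conjugate points.

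\begin{known}[{\cite[Theorem 1.4]{A}}]
Let $\gamma$ be a simple closed geodesic on a Riemannian two-sphere. For each $p/q$ strictly between $1$ and $\rho$, some closed geodesic is a $(p,q)$ satellite of $\gamma$.
\end{known}

Hryniewicz, Momin and Salom\~ao \cite{HMS} proved a version for Reeb flows. It retains a twist condition and prescribes a homotopy class in the complement of a link. Alves and Mazzucchelli \cite{AM} used the method of \cite{A} to obtain stability and forcing theorems for other flat knot types. For arbitrary metrics on $S^2$ there are infinitely many closed geodesics \cite{Ba,Fr,Hi}, and Albach \cite{Al} showed that their number grows with exponent at least two. These counting results do not determine flat knot types.

There are non-Zoll metrics about which Angenent's theorem says nothing. An example is $h(\vartheta)^2d\vartheta^2+\sin^2\vartheta\,d\phi^2$, where $h\ge1$ equals $1$ near the poles and the equator but not everywhere. By \eqref{eq:clairaut} below, its simple closed geodesics are the meridians and the great circles along which $h=1$. All of them have $\rho=1$.

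\subsection{Existence and forcing of satellites}
All metrics in this paper are $C^\infty$.

\begin{theorem}\label{thm:main}
For a Riemannian metric $g$ on $S^2$, exactly one of the following holds.
\begin{enumerate}
\item[\rm(a)] The metric is Zoll.
\item[\rm(b)] There are a simple closed geodesic $\gamma$ and a positive number $\sigma\ne1$ such that, for every $p/q$ strictly between $1$ and $\sigma$, at least two geometrically distinct closed geodesics are $(p,q)$ satellites of $\gamma$.
\end{enumerate}
\end{theorem}

The proof also locates $\gamma$. Suppose that all simple closed geodesics have conjugate points, as happens when $K>0$, and let $\gamma_1$ be a shortest one. Then either $\gamma_1$ works, with $\sigma<1$, or a longest simple closed geodesic meeting $\gamma_1$ twice works, with $\sigma>1$. The argument is indirect and gives no estimate for $|\sigma-1|$.

The next theorem produces the whole interval from a single satellite.

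\begin{theorem}\label{thm:force}
Let $\gamma$ be a simple closed geodesic of $(S^2,g)$, and suppose that some closed geodesic is a $(p_0,q_0)$ satellite of $\gamma$. Then for every $p/q$ strictly between $1$ and $p_0/q_0$, at least two geometrically distinct closed geodesics are $(p,q)$ satellites of $\gamma$. They can be chosen of length at most $Cq$, where $C$ is independent of $p$ and $q$.
\end{theorem}

Thus the ratios $p/q$ realized around a given $\gamma$, together with $1$, are always the rational points of an interval. Every ratio other than $1$ in the interior of this interval is realized twice. This includes all ratios in Angenent's theorem; a Lyusternik--Schnirelmann bound on multiplicities is mentioned without proof in \cite[\S1]{A}. Theorem \ref{thm:force} needs no nonresonance condition and no surface of section. It is a counterpart for flat knots of the theorems of Hall \cite{Ha} and Boyland \cite{Bo} on monotone periodic orbits of annulus maps.

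\bigskip\centerline{\bf Contents}\smallskip
\noindent 1. Introduction\\
2. Flat knots\\
3. Curve shortening\\
4. Curve shortening near closed geodesics\\
5. Entire solutions in a flat knot type\\
6. Entire solutions consisting of simple curves\\
7. Existence theorems for closed geodesics\\
8. Appendix\\
References

\section{Flat knots}

From now on $\gamma$ is the equator, $\gr$ is the round metric, and every metric under consideration has $\gamma$ as a geodesic. We write $G_n$ for the great circle with pole $n\in S^2$, and $n_0$ for the north pole. A curve or a metric is \emph{symmetric} if it is invariant under the antipodal map.

\subsection{The class of satellites}
For coprime $p\ne q$ let $\cB=\cB_{p,q}$ be the type of \eqref{eq:model}, oriented by increasing $\phi$. It is open in the $C^1$ topology. The \emph{phase} $\zeta(\alpha)\in\R/2\pi\Z$ of $\alpha\in\cB$ is the sum of the longitudes of its $2p$ crossings with $\gamma$. We write $m\gamma$ for the $m$-fold cover of $\gamma$, reversed if $m<0$.

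\begin{lemma}\label{lem:closure}
No curve lies in $\cB$ together with its reverse. A curve in the closure $\bar\cB$ which is transverse to $\gamma$ is not a multiple cover. If $m\gamma\in\bar\cB$, then $m=q$.
\end{lemma}

\begin{proof}
The unit vectors not tangent to $\pm\gamma$ form a manifold diffeomorphic to $\mathbb T^2\times\R$. In the Euler angles of \cite[\S2.8]{A}, the tangent lift of a small graph over $m\gamma$, $m>0$, with $2p$ simple zeros has homology class $(p,m-p)$. The lift of the reversed graph has class $(p,p-m)$. Since $(p,q-p)$ is primitive and $q\ne p$, the first two claims follow, and so does $-q\gamma\notin\bar\cB$.

The lifts of a flat knot and of its reverse are disjoint in the unit tangent bundle $\R\mathbb P^3$. Their rational linking number is therefore constant on $\cB$. For $\gamma$ it is $\pm\frac12$, and so for a curve near $m\gamma$ it is $\pm m^2/2$. Hence $m^2=q^2$.
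\end{proof}

\subsection{Ellipsoids of revolution}
For $b>0$ let $e_b=\gr+(b^2-1)dz^2$. With $z=\cos\vartheta$ this is
\[
e_b=h^2d\vartheta^2+\sin^2\vartheta\,d\phi^2,\qquad h^2=z^2+b^2(1-z^2).
\]
It is symmetric and positively curved. The equator has length $2\pi$ and $\rho=1/b$. The meridians are closed geodesics of a common length $M=M(b)$, and $M-2\pi$ has the sign of $b-1$.

\begin{lemma}\label{lem:ell}
Let $p/q$ lie strictly between $1$ and $1/b$.
\begin{enumerate}
\item[\rm(i)] The closed geodesics of $e_b$ in $\cB_{p,q}$ cross each meridian $2q$ times and have a common length $\ell_{p,q}$. One has $\ell_{p,q}/p\to M$ as $p/q\to1$. If $b<1$, then $\ell_{p,q}<2\pi q$.
\item[\rm(ii)] If $p/q$ lies strictly between $1$ and $p_0/q_0$, then closed geodesics of $e_b$ in $\cB_{p,q}$ and $\cB_{p_0,q_0}$ cross $2pq_0$ times.
\item[\rm(iii)] If $b>1/2$, the only simple closed geodesics are the equator and the meridians.
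\end{enumerate}
\end{lemma}

\begin{proof}
By Clairaut's relation, a geodesic other than the equator or a meridian is a graph over the longitude which oscillates between two latitudes $\pm i$. Expressed in terms of $\vartheta$, its arclength element and its longitude element are $h$ times those of a great circle $G$ of inclination $i$. Thus one full oscillation has
\begin{equation}\label{eq:clairaut}
\text{length}=\int_G h\,ds_\circ,\qquad \text{advance in longitude}=\int_G h\,d\phi .
\end{equation}
As $i$ increases from $0$ to $\pi/2$, the second integral moves strictly monotonically from $2\pi b$ to $2\pi$. If such a geodesic is simple and closed, its advance is $2\pi$ divided by an integer. This proves (iii).

A geodesic in $\cB_{p,q}$ oscillates $p$ times. It winds $q$ times, as one sees by scaling its height to zero and using Lemma \ref{lem:closure}. Hence $q/p$ determines $i$, and $i$ increases to $\pi/2$ as $p/q\to1$. If $b<1$, both $h$ and $d\phi/ds_\circ$ increase with $|z|$ along $G$, and the latter has mean $1$. The first integral in \eqref{eq:clairaut} is then smaller than the second. This proves (i).

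In (ii), the first geodesic has the larger inclination. Each of its $2p$ monotone arcs traverses the band containing the second geodesic, and is the steeper of the two at every crossing. All crossings on this arc therefore have the same sign, so there are $q_0$ of them.
\end{proof}

\subsection{Metrics for which a given satellite is a geodesic}
Fix $p_0\ne q_0$. A \emph{marked metric} is a pair $(g,c)$ in which $c\in\cB_{p_0,q_0}$ is a geodesic of $g$.

\begin{lemma}\label{lem:link}
Any two marked metrics are joined by finitely many steps of two kinds: a change of $g$ with $c$ fixed, and a smooth path of marked metrics.
\end{lemma}

\begin{proof}
Let $c_\lambda$ be a smooth family in $\cB_{p_0,q_0}$ whose $g$-curvature vanishes within a fixed distance of the crossing points of $\gamma\cup c_\lambda$. The curvature is supported on disjoint embedded arcs. In tubular neighborhoods of these arcs take a function $f_\lambda$ which vanishes on $c_\lambda$ and whose normal derivative is the curvature, and cut it off away from $\gamma$ and the other strands. Then $(e^{2f_\lambda}g,c_\lambda)$ is a smooth path of marked metrics. We may take $f_\lambda=0$ whenever $c_\lambda$ is already a geodesic.

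Given $(g,c)$, displace the strands through the multiple points of $\gamma\cup c$ slightly, keeping them geodesic near the crossings. The construction joins $(g,c)$ to a marked metric whose diagram $\gamma\cup c$ has only double points.

By transversality, two such diagrams of the same type differ by ambient isotopies preserving $\gamma$ and finitely many passages through an ordinary triple point. An ambient isotopy carries the metric along. A passage can be drawn with all strands equal to arcs of great circles near the crossings, so the construction applies to it with $g=\gr$. Steps of the first kind connect the resulting paths.
\end{proof}

\section{Curve shortening}

\subsection{Schedules}
A \emph{schedule} is a piecewise constant family of metrics $g_t$, $t\in\R$, with finitely many switching times. The intervals of constancy are its \emph{stages}. A \emph{solution} is a continuous family of closed curves $\alpha_t$ which moves by curve shortening in each stage. We measure the length $L(\alpha_t)$ with $g_t$. Within a stage
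\begin{equation}\label{eq:length}
\frac{d}{dt}L(\alpha_t)=-\int\kappa^2\,ds .
\end{equation}
A solution is \emph{immortal} if it exists for all large $t$. It is \emph{entire} if it exists for all $t\in\R$ and has bounded length. We put
\[
L^\pm(\alpha)=\lim_{t\to\pm\infty}L(\alpha_t).
\]
By monotonicity, $L^+$ is upper semicontinuous and $L^-$ is lower semicontinuous under convergence on compact time intervals.

Besides short time existence, continuous dependence and parabolic smoothing \cite{A90}, we use the following two results.

\medskip\noindent\emph{Sturm's theorem} (\cite{A88}, \cite[\S3.4]{A}).
A nonzero solution of
\begin{equation}\label{eq:lin}
v_t=av_{xx}+bv_x+cv,\qquad a>0,
\end{equation}
on a circle has finitely many zeros at each time after the initial one. Neither the number of zeros nor the number of sign changes increases. Near a multiple zero there are at least two zeros shortly before, and at most one shortly after.

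The same holds for the intersections of two geometrically different solutions of curve shortening, and for the self-intersections of a solution which is not a multiple cover. In particular solutions are unique backward in time, and tangencies occur at a discrete set of times. By parity, each tangency removes at least two intersections. These statements persist at a switching time: for the past one prolongs the earlier flow, and for the future one uses the maximum principle.

\medskip\noindent\emph{Singularities} (\cite{Gr}, \cite[\S\S5.3, 5.4]{A}).
A solution with finite lifetime either shrinks to a point or develops embedded loops with a transverse convex corner and arbitrarily small area. As long as a solution has no self-tangency, a loop of this kind with small area can be continued as a filled loop, and its area decreases at rate at least $\pi/2$.

\medskip
In particular a simple curve either shrinks to a point or is immortal. For a schedule of symmetric metrics, a symmetric simple curve stays symmetric and is therefore immortal.

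\subsection{Compactness}

\begin{lemma}\label{lem:cpt}
Let $\alpha^j$ be solutions on an open interval $I$, for schedules with the same switching times and smoothly convergent metrics. Suppose that their lengths are uniformly bounded, and that the curves $\alpha^j_t$ are all simple or all in $\cB$. Then a subsequence converges smoothly on compact subintervals. In the first case the limit consists of simple curves. In the second it is $q\gamma$ or lies in $\cB$ for all $t\in I$.
\end{lemma}

\begin{proof}
By \eqref{eq:length}, any fixed subinterval contains times $t_j$ at which $\int\kappa^2ds$ is bounded. Such a bound gives a lower bound for the length. It persists for a definite time, because $\frac d{dt}\int\kappa^2\le C(1+\int\kappa^2)^3$. By smoothing, a subsequence converges smoothly at a slightly later time. It continues to converge for as long as the limit solution exists.

Suppose that the limit becomes singular at $T\in I$. If it shrinks to a point, then for large $j$ the solution $\alpha^j$ lies inside a tiny circle just before $T$, and cannot outlive this circle. Otherwise the limit has a loop of tiny area with a transverse convex corner, and so does $\alpha^j$. This is impossible for a simple curve. For a curve in $\cB$ it forces a singularity or a self-tangency within a tiny time. Each case contradicts $T\in I$. A diagonal argument now gives convergence on $I$.

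A limit of simple curves has no transverse self-intersections, and on the sphere it cannot be a multiple cover of a simple curve. Sturm's theorem shows that it is simple at all times.

In the second case, suppose that the limit is not $q\gamma$. By Lemma \ref{lem:closure} and Sturm's theorem it is a flat knot relative to $\gamma$ outside a discrete set of times. At all other times than these it lies in $\cB$. Its intersection numbers therefore never drop, so there are no exceptional times.
\end{proof}

Applying the lemma to time translates, we see that a solution of either kind with bounded length on a half line subconverges to closed geodesics of length $L^\pm$. We call them its \emph{limit geodesics}.

\subsection{Differences of solutions}
The difference of two nearby solutions, written as graphs, satisfies an equation \eqref{eq:lin}. The following lemma belongs to the Floquet theory of such equations; compare \cite{CLM}. We prove it in \S\ref{sec:app}.

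\begin{lemma}\label{lem:lin}
Let $v_j$ solve equations \eqref{eq:lin} on a circle, for $t$ in an open interval. Suppose that the coefficients converge smoothly in each stage to those of another such equation. If each $v_j(t)$ has exactly $2m$ zeros, all simple, then after multiplication by constants a subsequence converges smoothly on compact subintervals to a solution with the same property.
\end{lemma}

\section{Curve shortening near closed geodesics}

\subsection{Growth rates}
Fix a metric. For $r>0$ let $J_r$ be the set of $\lambda$ for which solutions of $y''+(K-\lambda)y=0$ along $\gamma$ have on average $2r$ zeros per period. It is a compact interval, and
\begin{equation}\label{eq:order}
\min J_r>\max J_{r'}\quad\text{if } r<r'.
\end{equation}
It lies in $(-\infty,0)$ if $\rho<r$, and in $(0,\infty)$ if $\rho>r$. On $q\gamma$, the eigenfunctions of $\partial_s^2+K$ with $2p$ zeros have their eigenvalues in $J_{p/q}$; see \cite[\S4.1]{A}.

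\begin{lemma}\label{lem:rate}
Given $p,q\ge1$ and $\eps>0$, there are $\delta,S>0$ with the following property. Suppose that two solutions are within $\delta$ of $q\gamma$ in $C^2$ during $[t-S,t+S]$, and that their difference $w$, in Fermi coordinates, has exactly $2p$ simple zeros throughout. Then $\frac d{dt}\log\|w\|_{L^2}$ is within $\eps$ of $J_{p/q}$ at time $t$.
\end{lemma}

\begin{proof}
Otherwise let $\delta\to0$ and $S\to\infty$. Lemma \ref{lem:lin} gives a solution of $v_t=v_{ss}+Kv$, defined for all $t$ and always having $2p$ simple zeros, for which $\frac d{dt}\log\|v\|\notin J_{p/q}$ at $t=0$. The same lemma, applied to time translates of $v$, gives $\|v(t-1)\|\le C\|v(t)\|$ for all $t$. So $v$ grows at most exponentially in backward time, and its eigenfunction expansion is finite. The terms which dominate as $t\to\pm\infty$ have $2p$ zeros. All eigenvalues in the expansion therefore lie in $J_{p/q}$, a contradiction.
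\end{proof}

\begin{corollary}\label{cor:stable}
If $\rho>p/q$, no solution in $\cB$ converges to $q\gamma$ as $t\to+\infty$. If $\rho<p/q$, every $C^2$ neighborhood $\cU$ of $q\gamma$ contains an open neighborhood $\cU'$ such that a solution starting in $\cU'\cap\cB$ stays in $\cU$ as long as it stays in $\cB$.
\end{corollary}

\begin{proof}
Take $q\gamma$ as one of the two solutions in Lemma \ref{lem:rate}. The first claim follows at once. In the second case, while a solution stays in $\cB$ and within $\delta$ of $q\gamma$, its $L^2$ distance from $q\gamma$ decreases, except possibly during the first and last $S$ units of time. During these it grows by a bounded factor. Smoothing bounds the $C^2$ distance by the $L^2$ distance one unit of time earlier. So a solution which starts close enough does not reach distance $\delta$ while in $\cB$.
\end{proof}

\subsection{Metrics whose simple closed geodesics are unstable}
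Consider the condition
\begin{equation}\tag{U}
\text{every simple closed geodesic has }\rho>0 .
\end{equation}
Equivalently, on every simple closed geodesic the top eigenvalue of $\partial_s^2+K$, whose eigenfunction is positive, is itself positive. The metrics $\gr$ and $e_b$ satisfy (U).

\begin{lemma}\label{lem:meet}
If the last metric of a schedule satisfies {\rm(U)}, any two immortal simple solutions meet at every time at which both are defined.
\end{lemma}

\begin{proof}
Two simple closed geodesics of the last metric cannot be disjoint. Indeed, a shortest noncontractible curve in the closed annulus between them would be a simple closed geodesic, and by (U) it could be shortened by pushing it to either side.

Suppose that two immortal solutions are disjoint at some time, and hence at all later times. Along any sequence $t_j\to\infty$ their limit geodesics do not cross, so they coincide. Thus the Hausdorff distance $d(t)$ between the solutions tends to zero. Choose $t_j\to\infty$ with $d(t)\le d(t_j)$ for $t\ge t_j$. Lemma \ref{lem:lin} with $m=0$ gives a positive solution of $v_t=v_{ss}+Kv$ on a simple closed geodesic which is bounded for $t\ge0$. Its inner product with the top eigenfunction grows exponentially, a contradiction.
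\end{proof}

\begin{lemma}\label{lem:bound}
If $g$ satisfies {\rm(U)}, the simple closed geodesics meeting $\gamma$ in exactly two points have bounded length.
\end{lemma}

\begin{proof}
Otherwise there are arbitrarily long geodesic arcs disjoint from $\gamma$. Since $\gamma$ has conjugate points, a geodesic passing close to $\gamma$ crosses it within a bounded length. The arcs, centered at their midpoints, thus subconverge to a complete geodesic $c$ at positive distance from $\gamma$.

Evolve a simple closed curve which separates $\gamma$ from $c$. By the maximum principle it never meets $\gamma$ or the closure of $c$, so it cannot shrink to a point. This contradicts Lemma \ref{lem:meet}.
\end{proof}

\subsection{The round sphere}
A curve which is $C^2$ close to a great circle is a graph, with no first Fourier mode, over a suitable nearby great circle. The operator $\partial_s^2+1$ is invertible on such functions. Hence the graph function satisfies $\|u\|_{H^2}\le C\|\kappa\|_{L^2}$, and
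\begin{equation}\label{eq:loj}
|L-2\pi|\le C\|\kappa\|_{L^2}^2 .
\end{equation}

\begin{lemma}\label{lem:round}
Consider simple solutions for $\gr$ with a fixed bound on their length.
\begin{enumerate}
\item[\rm(i)] For each $\eps>0$ there is $R_0$ such that a solution on $[0,R]$ stays within $\eps$, in $C^2$, of a single great circle during $[R_0,R-R_0]$. In particular an immortal solution converges to a great circle, which depends continuously on the solution.
\item[\rm(ii)] Two immortal solutions which always meet in exactly two points have different limits.
\item[\rm(iii)] A solution on $(-\infty,0]$ consists of round circles parallel to one great circle, its limit at $-\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) An entire simple solution has $L^-=L^+=2\pi$, and so is a stationary great circle. By Lemma \ref{lem:cpt}, for large $R_0$ our solution is close to the set of great circles during $[R_0,R-R_0]$. From \eqref{eq:length} and \eqref{eq:loj} we get
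\[
\int\|\kappa\|_{L^2}\,dt\le C\sup|L-2\pi|^{1/2}
\]
on this interval. The vector $\int x\times dx$, which equals $2\pi n$ on $G_n$, moves with speed at most $C\|\kappa\|_{L^2}$. It is therefore almost constant.

(ii) The same inequalities show that the convergence is exponential. If the limits agreed, the difference of the solutions would decay exponentially. This contradicts Lemma \ref{lem:rate}, since $J_1=\{0\}$.

(iii) Let $a$ be the enclosed area. The Gauss--Bonnet formula gives $a'=-\int\kappa\,ds=a-2\pi$. The isoperimetric deficit $L^2-a(4\pi-a)\ge0$ thus has derivative $2(\int\kappa)^2-2L\int\kappa^2\le0$. It tends to zero as $t\to-\infty$, so it vanishes identically. The curves are round circles, and these move through parallel circles.
\end{proof}

\subsection{Moving great circles}

\begin{lemma}\label{lem:H}
Let $A\subset S^2$ be compact, with $A\cap(-A)=\varnothing$ and $n_0\in A\cup(-A)$. There is a smooth even function $H:S^2\to[0,1]$ whose only critical values are $0$ and $1$, such that $H^{-1}(0)=\{\pm n_0\}$ and $H<1$ on $A$.
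\end{lemma}

\begin{proof}
Take a smooth odd function which is positive on $A$ and has $0$ as a regular value. Its nodal domains are the vertices of a tree whose edges are the nodal circles. The antipodal map acts on this tree without fixing a vertex, so it preserves a nodal circle $\Gamma$. In $\R\mathbb P^2$ this circle becomes a one-sided simple closed curve, whose complement is a disc. Some diffeomorphism commuting with the antipodal map therefore takes $\Gamma$ to the equator and preserves $\{\pm n_0\}$. Let $H$ be the pullback of $1-z^2$.
\end{proof}

The next lemma rests on the first order analysis of nearly round metrics, which goes back to Poincar\'e \cite{Po}.

\begin{lemma}\label{lem:steer}
Let $H:S^2\to[0,1]$ be a smooth even function whose critical values are $0$ and $1$, with $H(n_0)\in\{0,1\}$. Let $X\subset\{H<1\}$ be compact, and let $\cV$ be a $C^2$ neighborhood of $\{G_n:H(n)=0\}$. Then there are a symmetric metric $g'$ with $\gamma$ as a geodesic, and a time $T$, such that curve shortening for $g'$ takes every $G_n$ with $n\in X$ into $\cV$ at time $T$.
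\end{lemma}

\begin{proof}
The Funk transform is bijective on smooth even functions (see \cite{Gu}). So $H(n)=\int_{G_n}f_0\,ds_\circ$ for a smooth even $f_0$. Let $\chi$ be an even cutoff function equal to $1$ near $0$, and put
\[
f=f_0-z\,\chi(z/\eta)\,\partial_zf_0(\phi,0).
\]
This function is even and has zero normal derivative along $\gamma$. The correction is $O(\eta)$, has bounded gradient, and is supported in a strip of width $O(\eta)$. As $\eta\to0$, the transform $\tilde H$ of $f$ therefore converges to $H$ uniformly, and in $C^1$ away from $\pm n_0$.

Choose $\delta>0$ so that $H<1-3\delta$ on $X$, and $G_n\in\cV$ whenever $H(n)\le3\delta$. Fix $\eta$ so that $|\tilde H-H|<\delta$ and $\tilde H$ has no critical value in $[\delta,1-\delta]$. The metrics $g_\eps=(1+\eps f)^2\gr$ are symmetric and have $\gamma$ as a geodesic. Their length functionals are
\[
L_\eps=L_\circ+\eps\int f\,ds_\circ .
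\]

As $\eps\to0$, simple closed geodesics of $g_\eps$ of bounded length subconverge to great circles $G_n$. Varying the geodesics by rotations, which preserve $L_\circ$, shows that $d\tilde H(n)=0$. Their round curvature is $O(\eps)$, so by \eqref{eq:loj} their lengths are $2\pi+\eps\tilde H(n)+o(\eps)$.

For $n\in X$, the solution starting at $G_n$ is symmetric and immortal, and its length is less than $2\pi+\eps(1-2\delta)$. For small $\eps$ its limit length must then be less than $2\pi+2\delta\eps$. Since $X$ is compact, all these solutions have $L_\eps<2\pi+2\delta\eps$ from a common time $T_\eps-1$ on.

A symmetric closed curve has $L_\circ\ge2\pi$, with equality only for great circles. Hence these curves satisfy $\int f\,ds_\circ<2\delta$. By Lemma \ref{lem:cpt}, as $\eps\to0$ the curves at time $T_\eps$ subconverge smoothly to great circles $G_n$ with $\tilde H(n)\le2\delta$. These lie in $\cV$, so we can take $g'=g_\eps$ and $T=T_\eps$ for a small $\eps$.
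\end{proof}

\section{Entire solutions in a flat knot type}

Consider the identity maps from $\gr$ to the first metric of a schedule, and from each metric to the next. The \emph{distortion} $D$ of the schedule is the product of their Lipschitz constants, each replaced by $1$ if it is smaller.

\begin{proposition}\label{prop:entire}
Let $t_0\in\R$ and $\zeta_0\in\R/2\pi\Z$. Suppose that the schedule either
\begin{enumerate}
\item[\rm(a)] ends with $e_b$, where $1/b<p/q<1$, or
\item[\rm(b)] begins with $e_b$, where $1<p/q<1/b$.
\end{enumerate}
Then there is an entire solution $\alpha$ in $\cB$ with $\zeta(\alpha_{t_0})=\zeta_0$ and $L(\alpha_t)\le7Dq$ for all $t$, whose limit geodesics at the ellipsoid end lie in $\cB$.
\end{proposition}

\subsection{A family of initial curves}
Let $V$ be the space of real trigonometric polynomials of degree less than $p$ in $\phi/q$. It has dimension $2p-1$. Let $P$ be the $L^2$ projection onto $V$.

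Let $W$ be the set of $v\in V$ for which $\sin(p\phi/q)+v(\phi)$ has $2p$ real zeros $\phi_i$, counted with multiplicity. This function is then a multiple of $\prod_i\sin((\phi-\phi_i)/2q)$. Comparison of the leading terms shows that $W$ is compact, and that $\sum\phi_i$ equals a constant $c_0$ modulo $2\pi$. For small $r>0$ let $X_r$ be the compact set of graphs
\begin{equation}\label{eq:init}
z=r\bigl(\sin(p(\phi-\theta)/q)+v(\phi-\theta)\bigr),\qquad v\in W,\quad\theta\in\R .
\end{equation}
If this graph lies in $\cB$, we lift its phase to the real number $2p\theta+c_0$. We continue the lift along a solution for as long as it stays in $\cB$.

To a graph $z=u(\phi)$ we associate the $q$ functions
\begin{equation}\label{eq:diffs}
u,\qquad u(\cdot+2\pi l)-u\quad(1\le l<q).
\end{equation}
The graph is a flat knot relative to $\gamma$ exactly when all their zeros are simple. If it lies in $\cB$, they have $2p+2p(q-1)=2pq$ zeros in total. For a graph in $X_r$, each of them is a nonzero trigonometric polynomial of degree $p$, and so has at most $2p$ zeros with multiplicity. Since sign changes are not created, a curve in $X_r$ whose solution lies in $\cB$ for small positive times is itself in $\cB$. Together with Lemma \ref{lem:cpt} and backward uniqueness this gives the following statement.

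\medskip\noindent$(*)$\quad
\emph{Suppose that solutions start in $X_r$ at times $s_j\to s$ and stay in $\cB$ until times $t_j\to t\in(s,\infty]$. Then a subsequence converges to a solution which starts in $X_r$ and lies in $\cB$ during $[s,t)$.}

\subsection{A degree argument}
Suppose that the last metric of the schedule has $\rho<p/q$. Fix a time $t_+>t_0$ after the last switch. Choose $\cU'\subset\cU$ for this metric as in Corollary \ref{cor:stable}, with $\cU$ bounded in $C^2$ and its closure consisting of graphs. Let $r$ be so small that $X_r\subset\cU'$. Call a solution \emph{normalized} if it starts in $X_r$ at some time $s$ and has phase $\zeta_0$ at time $\max(s,t_0)$.

\begin{lemma}\label{lem:deg}
For each $s_0<t_0$ there is a normalized solution which starts at a time $s\in[s_0,t_+]$, stays in $\cB$ forever, and either has $s=s_0$ or avoids $\cU'$ for all $t\ge t_+$.
\end{lemma}

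\begin{proof}
Suppose that the second alternative does not occur. By $(*)$, if $t_1$ is large, every normalized solution which starts during $[s_0,t_+]$ and stays in $\cB$ until $t_1$ visits $\cU'$ during $[t_+,t_1-1]$. It then remains in $\cU$ until $t_1$. Solutions in $\cB$ which start in $X_r$ after $t_+$ remain in $\cU$ too.

Let $O$ be the set of $(s,v,\theta)\in[s_0,t_1]\times V\times\R$, with $v\in W$, for which the solution starting from \eqref{eq:init} at time $s$ lies in $\cB$ during $[s,t_1]$ and is a graph $u$ at time $t_1$. It is open in $[s_0,t_1]\times V\times\R$. Lift $\zeta_0$ to $\R$, and let $\tilde\zeta$ be the lifted phase at time $\max(s,t_0)$. Define
\[
F:O\to V\times\R,\qquad F(s,v,\theta)=(Pu,\ \tilde\zeta-\zeta_0).
\]

We claim that $F^{-1}(0)$ is compact. Take a sequence of zeros whose starting times and initial curves converge. If $s_j\to t_1$, the limit has $v=0$ and lies in $\cB$. Otherwise $(*)$ gives a limit solution in $\cB$ during $[s,t_1)$. It lies in $\bar\cU$ near $t_1$, so it extends to $t_1$, where it is a graph $u$ with $Pu=0$.

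Each function \eqref{eq:diffs} is then orthogonal to $V$, and is nonzero by backward uniqueness. It has at least $2p$ sign changes, since otherwise an element of $V$ would have the same sign pattern. Just before $t_1$ these functions have only $2pq$ zeros in total. By Sturm's theorem they have no multiple zero at $t_1$, so the limit lies in $\cB$ at $t_1$ as well.

In both cases the increments of the lifted phase along our solutions converge. The equation $\tilde\zeta=\zeta_0$ then shows that the $\theta_j$ converge. This proves the claim.

The Brouwer degree of $F(s,\cdot)$ at $0$ is consequently independent of $s$. For $s=t_1$,
\[
F(t_1,v,\theta)=\bigl(r\,v(\cdot-\theta),\ 2p\theta+c_0-\zeta_0\bigr)
\]
has a single zero, which is nondegenerate. Hence $F(s_0,\cdot)$ has a zero. Letting $t_1\to\infty$ and using $(*)$ gives the first alternative.
\end{proof}

\subsection{Proof of Proposition \ref{prop:entire}}
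The round metric has no closed geodesic in $\cB$. Any solution for $\gr$ which stays in $\cB$ forever thus converges to $q\gamma$.

\medskip\noindent\emph{Case} (a). Replace the metric by $\gr$ before a very negative time $-R$. Since $1>p/q$, Corollary \ref{cor:stable} shows that no solution for $\gr$ stays in $\cB$ forever. By $(*)$, those starting in $X_r$ stay in $\cB$ only for a bounded time. So for very negative $s_0$ the second alternative of Lemma \ref{lem:deg} holds.

Let $r\to0$. The starting times tend to $-\infty$, for otherwise the solutions would lie in $\cU'$ at time $t_+$. The initial lengths tend to $2\pi q$. Lemma \ref{lem:cpt} gives an entire solution of length at most $7Dq$ which avoids $\cU'$ after $t_+$. It lies in $\cB$ and has phase $\zeta_0$ at $t_0$. Now let $R\to\infty$. Neither $\cU'$ nor $t_+$ depends on $R$, so the limit has the same properties. In particular $q\gamma$ is not one of its limit geodesics at $+\infty$.

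\medskip\noindent\emph{Case} (b). Replace the metric by $\gr$ after a large time $R$. Since $1<p/q$, Lemma \ref{lem:deg} applies, and its second alternative is impossible. Keep $r$ fixed and let $s_0\to-\infty$.

By $(*)$, the initial curves subconverge to a curve whose solution for $e_b$ stays in $\cB$ forever. By Corollary \ref{cor:stable} this solution has a limit geodesic in $\cB$, so its length tends to $\ell_{p,q}$. Our solutions therefore subconverge to an entire solution whose length in the first stage is at most $\ell_{p,q}<2\pi q$. This bound survives as $R\to\infty$. It shows that the resulting solution lies in $\cB$, and that $q\gamma$ is not one of its limit geodesics at $-\infty$. The phase condition passes to both limits. \qed

\section{Entire solutions consisting of simple curves}

In this section the last metric of every schedule satisfies (U), and there is no switch before time $0$.

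\subsection{A solution through every line element}
We evolve all round circles at once. The idea of evolving a whole incidence geometry by curve shortening was used on the projective plane by Hsu \cite{Hs} and Sabourau \cite{Sa}.

Let $\cM_j$ be the set of unoriented curves reached at time $-1$ by solutions which are round circles at time $-j$. The space of smooth curves has a countable base. We can therefore pass to a subsequence along which $\cM_j$ converges to a closed set $\cM$ in the sense of Kuratowski: every subsequential limit of elements of the $\cM_j$ is also a limit along the whole subsequence. We make this choice once for each first metric.

Let $\cZ$ be the set of entire simple solutions $\beta$ with $\beta_{-1}\in\cM$. By Lemma \ref{lem:cpt} and backward uniqueness, each member of $\cZ$ is a limit of solutions starting as round circles, along this same subsequence. The lengths of the members are uniformly bounded, $\cZ$ is compact, and $\gamma\in\cZ$.

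\begin{lemma}\label{lem:Z}
At each time, two distinct members of $\cZ$ meet transversally in exactly two points, and every line element is tangent to exactly one member. If all metrics of the schedule are symmetric, so are all members.
\end{lemma}

\begin{proof}
Distinct round circles meet at most twice, and so do their solutions. Hence two distinct members meet at most twice whenever they are transverse. They always meet, by Lemma \ref{lem:meet}. Their intersection number thus never drops, and they are never tangent.

Fix $j$ and $n\in S^2$, and start the circles $\{x\cdot n=\tau\}$, $|\tau|<1$, at time $-j$. The set of $\tau$ for which the disc $\{x\cdot n\ge\tau\}$ shrinks to a point is open and contains all $\tau$ near $1$. The corresponding set for the complementary disc is open and contains all $\tau$ near $-1$. So some $\tau=\tau(n)$ gives an immortal solution. It is unique by Lemma \ref{lem:meet}. Its graph is compact, so it is continuous in $n$.

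We obtain a family of immortal solutions parametrized by $\R\mathbb P^2$. As above, no two are ever tangent. At each time $t>-j$ their tangent lines define a continuous injection from a closed $3$-manifold to the projective tangent bundle $\PT$. It is onto by invariance of domain. Letting $j\to\infty$ gives a member of $\cZ$ through any prescribed line element.

Finally, a round circle is equal to or disjoint from its antipodal image. For a symmetric schedule, a member and its image therefore have no transverse intersections. By Lemma \ref{lem:meet} they coincide.
\end{proof}

\begin{lemma}\label{lem:lip}
For each compact interval $I$ there is $C$ such that all $\beta,\beta'\in\cZ$ satisfy
\[
\max_{t\in I}\operatorname{dist}_{C^3}(\beta_t,\beta'_t)\le C\min_{t\in I}\operatorname{dist}(\hat\beta_t,\hat\beta'_t).
\]
Here the distance on the right is the least distance between the tangent lifts in $\PT$.
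\end{lemma}

\begin{proof}
Take a sequence of pairs for which the ratio of the two sides is unbounded. By compactness and Lemma \ref{lem:Z}, both members subconverge to the same $\beta\in\cZ$. Write them as graphs over $\beta_t$ on a larger interval. Their difference has two simple zeros. By Lemma \ref{lem:lin}, the normalized differences subconverge to a function $v$ with $|v|+|v_x|>0$ everywhere. The ratio is therefore bounded after all.
\end{proof}

For an oriented line element $\xi$, let $k(t,\xi)$ and $k'(t,\xi)$ be the curvature and its arclength derivative for the member of $\cZ$ through $\xi$ at time $t$. On each compact part of a closed stage these functions are continuous and, by Lemma \ref{lem:lip}, uniformly Lipschitz in $\xi$.

\subsection{Long solutions with few tangencies}

\begin{proposition}\label{prop:average}
Let $\alpha^j$ be entire solutions with $L^-(\alpha^j)\to\infty$ and $L^+(\alpha^j)/L^-(\alpha^j)\to\omega>0$. Suppose that each $\alpha^j$ has, over all time, at most one tangency with each member of $\cZ$. Then some $\beta\in\cZ$ has $L^+(\beta)\ge\omega L^-(\beta)$.
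\end{proposition}

\begin{proof}
\emph{Step 1.} We show that for a compact interval $I$ in a closed stage,
\begin{equation}\label{eq:diss}
\int_I\int_{\alpha^j_t}(\kappa-k)^2\,ds\,dt\le C_I ,
\end{equation}
where $C_I$ is independent of $j$.

Cover $I\times\PT$ by finitely many small boxes with coordinates $(t,x,y,y')$. The members of $\cZ$ passing through a box are there graphs $y=Y(t,x;a)$. We take as label $a\in\R^2$ the value of $(Y,Y_x)$ at a fixed $(t,x)$. The labels form a bounded set. By Lemma \ref{lem:lip}, the maps $a\mapsto(Y,Y_x)(t,x;a)$ are uniformly bi-Lipschitz.

Let $y=u(t,x)$ be a local sheet of $\alpha^j$ whose tangent lines lie in the box. Let $a(t,x)$ be the label of the member tangent to it at $(t,x)$. Fix $(t_1,x_1)$ and put $w=u-Y(\cdot\,;a(t_1,x_1))$. Then
\[
C^{-1}|(w,w_x)(t,x)|\le|a(t,x)-a(t_1,x_1)|\le C|(w,w_x)(t,x)| .
\]
So $a$ is locally Lipschitz. If it is differentiable at $(t_1,x_1)$, its Jacobian there is comparable in absolute value to that of $(w,w_x)$. Since $w=w_x=0$ at this point, the latter Jacobian is $w_tw_{xx}$. Both graphs solve the curve shortening equation, so $w_t$ is a positive multiple of $w_{xx}$. Moreover $|w_{xx}|$ is comparable to $|\kappa-k|$. All factors are bounded above and below on the box. Thus
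\[
(\kappa-k)^2\le C|\det Da|
\]
almost everywhere. By hypothesis each label is attained at most once on all the sheets together. The area formula gives \eqref{eq:diss}.

\medskip\emph{Step 2.} Let $\mu^j_t$ be the arclength measure of $\alpha^j_t$, lifted to the unit tangent bundle and divided by $L^-(\alpha^j)$. These measures have bounded mass. Let $E_1$ be the geodesic vector field, $E_2$ the horizontal lift of the unit normal, and $E_3$ the generator of the rotation of the fibers. The lift of a solution has $s$-derivative $E_1+\kappa E_3$ and $t$-derivative $\kappa E_2+\kappa_sE_3$. For smooth $\Phi$, integration by parts gives
\begin{align}
0&=\int(E_1\Phi+\kappa E_3\Phi)\,d\mu^j_t,\label{eq:inv}\\
\frac d{dt}\int\Phi\,d\mu^j_t&=\int\bigl(\kappa E_2\Phi-\kappa(E_1+\kappa E_3)E_3\Phi-\kappa^2\Phi\bigr)\,d\mu^j_t .\label{eq:evol}
\end{align}
The integrands are at most quadratic in $\kappa$. By \eqref{eq:diss}, replacing $\kappa$ by $k$ causes an error which tends to zero in $L^1(I)$. Hence a subsequence of the $\mu_t^j$ converges, for every $t\in I$, to a weakly continuous family $\mu_t$. It satisfies \eqref{eq:inv} and \eqref{eq:evol} with $k$ in place of $\kappa$.

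By \eqref{eq:inv}, each $\mu_t$ is invariant under the flow of the Lipschitz vector field $E_1+kE_3$. The orbits of this flow are the lifts of the curves $\beta_t$, where $\beta$ is a member of $\cZ$ with either orientation. Writing $[\beta_t]$ for lifted arclength, we get
\[
\mu_t=\int[\beta_t]\,d\nu_t(\beta)
\]
for a finite measure $\nu_t$ on the oriented members. Undoing the integration by parts along each $\beta_t$ turns \eqref{eq:evol} into
\[
\frac d{dt}\int\Phi\,d\mu_t=\int(kE_2\Phi+k'E_3\Phi-k^2\Phi)\,d\mu_t .
\]
This linear transport equation has Lipschitz coefficients, so its measure solutions are determined by their initial values. For any fixed $\nu$, the family $\int[\beta_t]\,d\nu$ is a solution. Thus $\nu_t$ is constant on $I$. At a switching time all arclength measures are multiplied by one and the same continuous function of the line element, so $\nu_t$ does not change there either.

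\medskip\emph{Step 3.} Let $(-R,R)$ contain all switching times. Step 2 gives a single measure $\nu$ with
\[
\int L(\beta_{-R})\,d\nu=\lim\frac{L(\alpha^j_{-R})}{L^-(\alpha^j)}\le1,\qquad
\int L(\beta_{R})\,d\nu=\lim\frac{L(\alpha^j_{R})}{L^-(\alpha^j)}\ge\omega .
\]
The compact set $\{\beta\in\cZ:L(\beta_R)\ge\omega L(\beta_{-R})\}$ is therefore nonempty. It decreases as $R$ increases, and any $\beta$ in the intersection of these sets will do.
\end{proof}

\subsection{Consequences of the absence of satellites}

\begin{proposition}\label{prop:key}
Let $g$ satisfy {\rm(U)}, and let $\ell$ be the $g$-length of $\gamma$.
\begin{enumerate}
\item[\rm(a)] If no $\cB_{p,p+1}$ contains a closed geodesic of $g$, then for each schedule from $g$ to $e_2$ some $\beta\in\cZ$ has $L^+(\beta)/L^-(\beta)\ge M(2)/\ell$.
\item[\rm(b)] If no $\cB_{q+1,q}$ contains a closed geodesic of $g$, then for each schedule from $e_{3/4}$ to $g$ some $\beta\in\cZ$ has $L^+(\beta)/L^-(\beta)\ge \ell/M(3/4)$.
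\end{enumerate}
\end{proposition}

\begin{proof}
For large $p$, with $q=p+1$ in (a) and $q=p-1$ in (b), let $\alpha$ be given by Proposition \ref{prop:entire}. At the end of the schedule where the metric is $g$, it must converge to $q\gamma$. By Lemma \ref{lem:ell}(i), $L^+(\alpha)/L^-(\alpha)$ tends to the stated ratio as $p\to\infty$. By Proposition \ref{prop:average} it suffices to show that $\alpha$ has at most one tangency with each $\beta\in\cZ$. It has none with $\gamma$, so let $\beta\neq\gamma$.

At the ellipsoid end, $\beta$ subconverges to the equator or a meridian. Along a sequence of times tending to this end it therefore meets $\alpha$ in $2p$ or $2q$ points.

We claim that along a sequence of times tending to the other end the number is $2q$. If $\beta$ has a limit geodesic other than $\gamma$ there, this geodesic crosses $\gamma$ exactly twice, and the claim is clear. Otherwise $\alpha$ and $\beta$ are graphs of functions $u$ and $y$ which tend to zero. By Lemma \ref{lem:rate} their growth rates approach $J_{p/q}$ and $J_1$. In (a) we have $p/q<1$ and $t\to-\infty$, while in (b) we have $p/q>1$ and $t\to+\infty$. In both cases \eqref{eq:order} and Lemma \ref{lem:lin} give $\|u\|_{C^1}/\|y\|_{L^2}\to0$. Also $y/\|y\|_{L^2}$ subconverges to a function with two simple zeros. So $u-y$ has $2q$ zeros, as claimed.

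The intersection number thus drops by at most $2|p-q|=2$ in total. This allows at most one tangency.
\end{proof}

\section{Existence theorems for closed geodesics}

\subsection{Proof of Theorem \ref{thm:force}}
We may assume that $p_0\ne q_0$. Orient the given satellite $c$ so that $c\in\cB_{p_0,q_0}$. Choose $b$ with $p_0/q_0$ strictly between $1$ and $1/b$. By Angenent's theorem, $e_b$ has a closed geodesic $c_*\in\cB_{p_0,q_0}$. Use Lemma \ref{lem:link} to pass from $(g,c)$ to $(e_b,c_*)$ if $p_0<q_0$, and from $(e_b,c_*)$ to $(g,c)$ if $p_0>q_0$.

Turn this chain into a schedule by replacing each path $(g_\lambda,c_\lambda)$, $0\le\lambda\le1$, with stages of unit duration for the values $\lambda=0,1/m,\dots,1$. Each small switch has Lipschitz constant $1+O(1/m)$. The distortion is therefore bounded by a number $D$ independent of $m$, $p$ and $q$.

Fix $p/q$, and consider entire solutions in $\cB=\cB_{p,q}$ of length at most $7Dq$. Let $N_i$ be the number of intersections of such a solution with the marked geodesic of stage $i$, at the midpoint of that stage. We claim that $N_{i+1}\le N_i$ if $m$ is large enough.

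When the marked geodesic does not change, this is Sturm's theorem. Suppose that it fails at small switches for a sequence $m\to\infty$. Translate the two stages to $(0,2)$ and pass to a limit by Lemma \ref{lem:cpt}. We get a single marked metric $(g_\lambda,c_\lambda)$ and a solution which is $q\gamma$ or lies in $\cB$. This solution is geometrically different from $c_\lambda$. So it is transverse to $c_\lambda$ at some times $t\in(\frac12,1)$ and $t'\in(1,\frac32)$, with intersection numbers $N\ge N'$. These numbers persist for large $m$. Then $N_i\ge N\ge N'\ge N_{i+1}$, a contradiction.

Fix such an $m$, and let $\alpha$ be given by Proposition \ref{prop:entire}. Its limit geodesics on the ellipsoid cross $c_*$ exactly $2pq_0$ times, by Lemma \ref{lem:ell}(ii). Throughout the stage in which the metric is $g$ we conclude that
\begin{align*}
\#(\alpha_t\cap c)&\ge2pq_0>2p_0q\qquad\text{if } p_0/q_0<p/q<1,\\
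\#(\alpha_t\cap c)&\le2pq_0<2p_0q\qquad\text{if } 1<p/q<p_0/q_0 .
\end{align*}
Every curve near $q\gamma$ meets $c$ exactly $2p_0q$ times. So during this stage $\alpha$ avoids a neighborhood of $q\gamma$ which is independent of $t_0$ and $\zeta_0$.

Let $t_0$ tend to infinity within this stage, translate it to $0$, and take a limit. For every $\zeta_0$ we obtain an entire solution for $g$ with phase $\zeta_0$ at time $0$. All its limit geodesics lie in $\cB$ and have length at most $7Dq$. If there were only one such geodesic, each of these solutions would have constant length and would equal that geodesic. Its phase would then take every value $\zeta_0$, which is absurd. So there are at least two, and they are geometrically distinct by Lemma \ref{lem:closure}. \qed

\subsection{Essential sets of geodesics}
Call a compact set of simple closed geodesics of $g$ \emph{essential} if each of its $C^1$ neighborhoods contains a loop of unoriented simple closed curves along which the orientation is reversed. If the set is not essential, the curves in some neighborhood of it can be oriented continuously. Evaluation of tangent lines in $\PT$, as in the next proof, was used by Mazzucchelli and Suhr \cite{MS} to characterize Zoll metrics by their simple length spectrum.

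\begin{lemma}\label{lem:ess}
Any two essential sets have a geodesic in common.
\end{lemma}

\begin{proof}
Take an orientation reversing loop near each set. The tangent lines of the first loop define a map from a Klein bottle to $\PT$. The loop exchanges the two discs bounded by its initial curve, so it sweeps over a generic point of $S^2$ an odd number of times. The Klein bottle thus has odd intersection number with a fiber of $\PT$.

Following one tangent line around the second loop gives a closed path in $\PT$ which does not lift to a closed path of unit vectors. Since the fiber generates $\pi_1(\PT)=\Z/4$, this path is an odd multiple of the fiber. It therefore meets the Klein bottle, and so a curve of the first loop is tangent to a curve of the second. Shrinking the neighborhoods gives two tangent geodesics, which must coincide.
\end{proof}

Suppose now that $g$ satisfies (U). Simple closed geodesics exist \cite{Gr}. Let $\gamma_1$ be a shortest one. The set consisting of $\gamma_1$ and the simple closed geodesics meeting it exactly twice is compact by Lemma \ref{lem:bound}. Let $\gamma_2$ be a longest element. Write $\ell_i$ for the length of $\gamma_i$, and $K_i$ for the compact set of all simple closed geodesics of length $\ell_i$.

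\begin{proposition}\label{prop:min}
If no closed geodesic is a $(p,p+1)$ satellite of $\gamma_1$, for any $p$, then $K_1$ is essential.
\end{proposition}

\begin{proof}
Take $\gamma=\gamma_1$ and $M=M(2)>2\pi$. Suppose that the curves in a neighborhood $\cN$ of $K_1$ can be oriented continuously.

Let $\cZ$ belong to the schedule which is $g$ for $t<0$ and $\gr$ for $t\ge0$. All members have $L^-\ge\ell_1$, so
\[
\cS=\{\beta\in\cZ:L^-(\beta)=\ell_1\}
\]
is compact. It contains $\gamma$. An entire simple solution for $g$ of length at most $\ell_1$ is a stationary element of $K_1$. By Lemma \ref{lem:cpt}, all members of $\cS$ therefore lie in $\cN$ at some common negative time. This orients them continuously.

By Lemma \ref{lem:round}(i), the poles of their oriented limits at $+\infty$ form a compact set $A\subset S^2$. By Lemmas \ref{lem:Z} and \ref{lem:round}(ii), $A\cap(-A)=\varnothing$. Take $H$ from Lemma \ref{lem:H}. Apply Lemma \ref{lem:steer} with $X=A$, and with $\cV$ a neighborhood of $\gamma$ on which the $e_2$-length is less than $M$. This gives $g'$ and $T$. For $R>0$ consider the schedule
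\[
g\ \text{ for } t<0,\qquad \gr\ \text{ for a time } R,\qquad g'\ \text{ for a time } T,\qquad e_2\ \text{ thereafter}.
\]
Proposition \ref{prop:key}(a) gives a member $\beta^R$ of its family with $L^+/L^-\ge M/\ell_1$. But $L^-\ge\ell_1$, and $L^+\le M$ by Lemma \ref{lem:ell}(iii). So $L^-(\beta^R)=\ell_1$ and $L^+(\beta^R)=M$.

Let $R\to\infty$. Along a subsequence, $\beta^R$ converges to some $\beta'\in\cS$, and $\beta^R_{R+t}$ converges to an entire solution $\beta''_t$ of the schedule $(\gr,g',e_2)$ with $L^+(\beta'')\ge M$. By Lemma \ref{lem:round}(i), the limit of $\beta''$ at $-\infty$ is the limit $G_n$ of $\beta'$ at $+\infty$, with $n\in A$.

By Lemma \ref{lem:round}(iii), $\beta''_0$ is a circle parallel to $G_n$. The solution starting at $G_n$ is symmetric and hence immortal, so Lemma \ref{lem:meet} gives $\beta''_0=G_n$. But then $\beta''_T\in\cV$, and $L^+(\beta'')<M$. This is a contradiction.
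\end{proof}

\begin{proposition}\label{prop:max}
If no closed geodesic is a $(q+1,q)$ satellite of $\gamma_2$, for any $q$, then $K_2$ is essential.
\end{proposition}

\begin{proof}
The curves $\gamma_1$ and $\gamma_2$ coincide or cross exactly twice. After a diffeomorphism, $\gamma=\gamma_2$ is the equator and $\gamma_1$ is a great circle. Put $M=M(3/4)<2\pi$. This is the least length of a simple closed geodesic of $e_{3/4}$. Suppose that the curves in a neighborhood $\cN$ of $K_2$ can be oriented continuously.

If a round circle is immortal for $g$, its limit geodesics equal $\gamma_1$ or meet it exactly twice. So it has $L^+\le\ell_2$. The set $\cS$ of immortal round circles with $L^+=\ell_2$ is therefore compact, and it contains $\gamma$. By Dini's theorem the lengths of their solutions converge uniformly to $\ell_2$. By Lemma \ref{lem:cpt} these solutions lie in $\cN$ at a common time, which orients $\cS$ continuously.

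The poles of these oriented circles form a compact set $A$. By Lemma \ref{lem:meet} no two distinct circles of $\cS$ are parallel, so $A\cap(-A)=\varnothing$. Take $H$ from Lemma \ref{lem:H}. By Lemma \ref{lem:round}(i), the set $\{G_n:H(n)=1\}$ has a neighborhood $\cV$ such that no solution for $\gr$ starting in $\cV$ converges to a $G_n$ with $n\in A$. Apply Lemma \ref{lem:steer} to $1-H$, this $\cV$, and the set $X=\{n:n\perp n_0\}$ of poles of the meridians. With the resulting $g'$ and $T$, consider the schedule
\[
e_{3/4}\ \text{ for } t<0,\qquad g'\ \text{ for a time } T,\qquad \gr\ \text{ for a time } R,\qquad g\ \text{ thereafter}.
\]
Proposition \ref{prop:key}(b) gives a member $\beta^R$ of its family with
\begin{equation}\label{eq:squeeze}
L^+(\beta^R)\ge\frac{\ell_2}{M}\,L^-(\beta^R)\ge\ell_2 .
\end{equation}

Let $R\to\infty$. Along a subsequence, $\beta^R$ converges to a member $\beta'$ of the family of the schedule $(e_{3/4},g',\gr)$, and $\beta^R_{T+R+t}$ converges to an entire solution $\beta''_t$ of the schedule $(\gr,g)$. By Lemma \ref{lem:round}, $\beta''_0$ is a round circle parallel to the limit $G_n$ of $\beta'$ at $+\infty$. Moreover
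\[
\ell_2\ge L^+(\beta'')\ge\limsup L^+(\beta^R).
\]
Together with \eqref{eq:squeeze}, this shows that $\beta''_0\in\cS$, so we may take $n\in A$. It also shows that $L^-(\beta^R)\to M$, whence $L^-(\beta')\le M$.

By Lemma \ref{lem:Z}, $\beta'$ is symmetric. A symmetric simple curve is immortal for $e_{3/4}$, so its $e_{3/4}$-length is at least $M$. Hence $\beta'$ has constant length $M$ for $t<0$, and is there a stationary meridian. But then $\beta'_T\in\cV$, which contradicts $n\in A$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Suppose that (b) fails. By Theorem \ref{thm:force}, no closed geodesic is a $(p,q)$ satellite, with $p\ne q$, of any simple closed geodesic. Angenent's theorem then implies (U). By Propositions \ref{prop:min} and \ref{prop:max}, both $K_1$ and $K_2$ are essential. Lemma \ref{lem:ess} gives $\ell_1=\ell_2$.

Take $\gamma=\gamma_1$, and let $\cZ$ belong to the constant schedule $g$. Each limit geodesic of a member equals $\gamma_1$ or meets it exactly twice, so its length lies between $\ell_1$ and $\ell_2$. Every member thus has $L^-=L^+=\ell_1$ and is a stationary simple closed geodesic. By Lemma \ref{lem:Z}, every line element is tangent to one of them. Hence $g$ is Zoll.

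Conversely, let $g$ be Zoll and let $\gamma$ be any of its geodesics. All geodesics have conjugate points, so (U) holds. The members of $\cZ$ again have $L^-=L^+$, so they are exactly the geodesics of $g$. By Lemma \ref{lem:Z}, every geodesic other than $\gamma$ is simple and meets $\gamma$ twice. It can be a $(p,q)$ satellite only for $p=q=1$, so (b) fails. \qed

\section{Appendix}\label{sec:app}

\subsection{Proof of Lemma \ref{lem:lin}}
Identify the circle with $\R/2\pi\Z$. Let $v$ have exactly $2m$ zeros $x_i$, all simple. We first show that its low Fourier coefficients control it as a distribution:
\begin{equation}\label{eq:low}
\Bigl|\int v\psi\,dx\Bigr|\le C_m\|\psi\|_{C^{2m}}\sum_{|l|\le m}|\hat v_l|\qquad\text{for all }\psi\in C^{2m}.
\end{equation}
The function $Q=\prod_i\sin((x-x_i)/2)$ is a trigonometric polynomial of degree $m$, and $vQ$ does not change sign. Interpolation at the $x_i$ gives a trigonometric polynomial $\Pi$ of degree at most $m$ with
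\[
|\Pi|\le C_m\|\psi\|_{C^{2m}},\qquad|\psi-\Pi|\le C_m\|\psi\|_{C^{2m}}|Q| .
\]
The constant is independent of the nodes, because interpolation extends continuously to coincident nodes as Hermite interpolation. Hence
\[
\Bigl|\int v\psi\Bigr|\le\Bigl|\int v\Pi\Bigr|+C_m\|\psi\|_{C^{2m}}\Bigl|\int vQ\Bigr| ,
\]
which proves \eqref{eq:low}.

Fix a time $t_0$ in the interval, and normalize $v_j$ so that the sum in \eqref{eq:low} equals $1$ at $t_0$. A subsequence of the $v_j(t_0)$ then converges in a Sobolev space of sufficiently negative order, and the limit is not zero. By linear parabolic smoothing, the $v_j$ converge smoothly for $t>t_0$ to the solution $v$ with this initial value.

This solution is not identically zero. By Sturm's theorem its zeros are simple outside a discrete set of times. Whenever they are simple there are exactly $2m$ of them, by $C^1$ convergence. So their number never drops, and they are simple at all times. Finally, let $t_0$ decrease to the left end of the interval, renormalize at one fixed later time, and take a diagonal subsequence. \qed

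\end{document}
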